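\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Invertibility of random square submatrices]{Invertibility of random square submatrices via random pivoting and harmonic tensors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a deterministic $n\times p$ unit-norm tight frame with coherence at most $(\log p)^{-10}$, whose matrix of squared inner products has a spectral gap. Under mild conditions on the dimensions, we prove that $n$ columns of $X$ chosen at random form a basis with probability tending to one. Moreover, the smallest singular values of this square submatrix, multiplied by $n\sqrt{1-n/p}$, have the same limit law as in the Gaussian case. This extends the theorems of Koml\'os and of Tao and Vu from matrices with independent entries to random submatrices of real Hadamard matrices, Fourier matrices and real equiangular tight frames, and to matrices with i.i.d.\ isotropic log-concave columns. The proof shows that Gram--Schmidt elimination with random pivots makes the remaining columns Gaussian.
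\end{abstract}

\maketitle

\section{Introduction}

\subsection{Problem statement}

Let $\F$ be $\R$ or $\C$, and let $X\in\F^{n\times p}$ have unit columns $X_1,\dots,X_p$ and coherence $\mu(X)=\max_{i\ne j}|X_i^*X_j|$. Draw a set $T$ of $s$ indices uniformly at random, and let $X_T$ be the matrix of the corresponding columns. How large can $s$ be if $X_T$ is to have a left inverse, and how large is that inverse? These questions underlie the analysis of sparse models with a fixed design, of uncertainty principles for generic supports, and of frames under random erasures.

The standard answers go back to Bourgain and Tzafriri \cite{BT}. Tropp \cite{TrCRAS} and Cand\`es and Plan \cite{CP} showed that $X_T$ is close to an isometry with high probability when
\[
\mu(X)\le \frac{c}{\log p},\qquad s\le \frac{c\,p}{\|X\|^2\log p}.
\]
Chr\'etien and Darses \cite{CD} gave a short proof with good explicit constants. The most favourable case is that of a tight frame, $XX^*=\frac pn I$, and the range is then $s\le cn/\log p$. The union of spikes and sines is studied in \cite{CR,TrSS}. For random rows of a flat unitary matrix, sparse recovery on random supports of size $cn$ was recently obtained in \cite{CZ}. When $s$, $n$ and $p$ are proportional, the limiting spectral distribution of $X_T$ is known for random Fourier submatrices \cite{Fa} and, following a conjecture of \cite{HZG}, for tight frames of nearly minimal coherence \cite{MMP,Ku}. The limiting distribution gives the rank of $X_T$ only up to an error $o(n)$.

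Linear algebra allows $s=n$. For matrices with independent entries this last case is a classical subject. Koml\'os \cite{Ko} proved that a square matrix of random bits is invertible with probability tending to one. Rudelson and Vershynin \cite{RV} found the order of the smallest singular value. Edelman \cite{Ed} computed its limit law for Gaussian matrices, and Tao and Vu \cite{TV} proved that this law is universal. These proofs use the independence of the entries within a column, through Littlewood--Offord or Berry--Esseen estimates. The lower bounds for log-concave columns \cite{AGLPT,Ti} use a density instead. A column of $X_T$ has neither property: it carries only $\log_2p$ random bits.

\subsection{Our contribution}

We treat the case $s=n$. Theorem \ref{main} states that $X_T$ is invertible with probability tending to one, and that its smallest singular values follow the Gaussian limit law. It applies to every tight frame with polylogarithmically small coherence and a spectral gap, under mild conditions on $n$ and $p$. Neither the gap nor a logarithmic bound on the coherence can be dropped (Section \ref{remarks}). Theorem \ref{rect} adds a tail bound for all $s\le n-\log^{20}p$.

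To our knowledge, even the invertibility statement is new for general Hadamard matrices, for equiangular tight frames, and for Fourier matrices of general order. In prime order all Fourier minors are nonzero by Chebotarev's theorem (see \cite{Tao}), but this does not give the size of the inverse.

We draw the columns one at a time, and project the others on the orthogonal complement of those already drawn. This is the uniform version of randomly pivoted Cholesky elimination \cite{CETW}. We first show that the projected frame remains incoherent, with nearly equal norms, until the dimension is polylogarithmic, and that its spectral gap improves on the way. We then show that this gap forces traceless tensors to contract at the rate of a uniformly random projection. As a result the last projected columns are nearly Gaussian, as they would be for a uniformly random subspace by \cite{Su,DF}. The final passage from these few columns to the whole matrix adapts the row sampling argument of Tao and Vu \cite{TV}.

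\subsection{Additional notations}

We write $|x|$ for the Euclidean norm and $\|x\|_r$ for the $\ell_r$ norm. For a matrix, $\|M\|$, $\|M\|_\HS$ and $\|M\|_{\max}$ are the operator norm, the Hilbert--Schmidt norm and the largest modulus of an entry. Singular values are listed in \emph{increasing} order, $\sigma_1(M)\le\sigma_2(M)\le\cdots$. The second \emph{largest} eigenvalue of a Hermitian matrix is $\lambda_2(M)$. The entrywise product is $\circ$, and $\one$ is the all-ones vector. We set $\beta=\dim_\R\F$ and
\[
L=\log p .
\]
For $G\succeq0$ let
\[
\psi(G)=\begin{cases}\lambda_2(G\circ G)&\text{if }\F=\R,\\
\max\{\lambda_2(G\circ\bar G),\ \|G\circ G\|\}&\text{if }\F=\C.\end{cases}
\]
By the Schur product theorem, $\psi$ is increasing for the semidefinite order. Also $\psi(DGD)\le\|D\|^4\psi(G)$ for positive diagonal $D$. We will use Schur's inequality $\|G\circ M\|\le\|M\|\max_jG_{jj}$.

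The letters $C,c$ denote positive constants which may depend on the parameter $\kappa\in(0,1)$ of Theorem \ref{main}. Throughout, $n$ and $p$ are sufficiently large.

\section{Preliminary results}

\subsection{Two concentration results}

The first is a direct consequence of the matrix Freedman inequality \cite[Theorem 1.2]{TrF}. It applies to complex scalars through their real and imaginary parts.

\begin{theo}[\cite{TrF}]\label{freedman}
Let $\xi_0,\dots,\xi_{b-1}$ be random Hermitian matrices of size at most $p$. Suppose that $\xi_t$ is measurable at time $t+1$ of a filtration, and let $\E_t$ be the conditional expectation at time $t$. If $\|\xi_t\|\le R$ and $\sum_t\|\E_t\xi_t^2\|\le v$ almost surely, then with probability at least $1-p^{-200}$,
\[
\max_{t\le b}\Big\|\sum_{r<t}(\xi_r-\E_r\xi_r)\Big\|\le C\big(\sqrt{vL}+RL\big).
\]
\end{theo}

The second is the quasi-isometry theorem of \cite{CD}; see \cite[Theorem 14.1]{FR} for complex matrices.

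\begin{theo}[\cite{CD}]\label{quasi}
There is $c_0>0$ with the following property. Let $Y$ be a full-rank matrix with $N$ unit columns and $\mu(Y)\le c_0/\log N$. If $B$ is a uniformly random set of $t\le c_0N/(\|Y\|^2\log N)$ indices, then
$\bP(\|Y_B^*Y_B-I\|>1/2)\le216\,N^{-50}$.
\end{theo}

\subsection{On Gaussian matrices and harmonic polynomials}

Let $\Gamma_d$ be a $d\times d$ matrix of independent standard Gaussian variables in $\F$, normalized by $\E|g|^2=1$. As $d\to\infty$, the variables $\sqrt d\,\sigma_i(\Gamma_d)$, $i=1,2,\dots$, converge jointly in law to positive variables $\zeta_1\le\zeta_2\le\cdots$ (see \cite{RR}). By \cite{Ed}, for $t\ge0$,
\begin{equation}\label{edelman}
\bP(\zeta_1>t)=e^{-t-t^2/2}\quad(\F=\R),\qquad \bP(\zeta_1>t)=e^{-t^2}\quad(\F=\C).
\end{equation}

If $f$ is a homogeneous polynomial of degree $2r$ on $\F^d=\R^{\beta d}$, then
\begin{equation}\label{harm}
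\mathsf Hf(y)=\sum_{i=0}^r\frac{(-1)^i\,|y|^{2i}\,\Delta^if(y)}{2^i\,i!\,\prod_{j=1}^i(\beta d+4r-2-2j)}
\end{equation}
is harmonic. This classical formula follows from the identity
\[
\Delta(|y|^{2i}g)=2i(\beta d+4r-2-2i)|y|^{2i-2}g+|y|^{2i}\Delta g,
\]
valid for $g$ homogeneous of degree $2r-2i$.

\subsection{On rescaled projections}

Let $P$ be an orthogonal projection of rank $d\ge1$ on $\F^J$, where $|J|=N\le p$, and put $\gamma=d/N$. We attach four numbers to $P$:
\begin{align*}
\eps(P)&=\max_j|P_{jj}/\gamma-1|,& m(P)&=\max_{i\ne j}|P_{ij}|/\gamma,\\
q(P)&=\max_i\Big(\gamma^{-3}\sum_{j\ne i}|P_{ij}|^4\Big)^{1/4},&\lambda(P)&=\psi(P)/\gamma .
\end{align*}
Since $\sum_j|P_{ij}|^2=P_{ii}$, we have $q(P)^4\le(1+\eps(P))\,m(P)^2$. All four numbers are at most $2$ when $\eps(P)\le1$. We call $P$ \emph{balanced} if $\eps(P)=0$. For $h\in\R^J$, let $P[h]$ be the orthogonal projection on the image of the range of $P$ under $\diag(e^{h_j})$.

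\begin{lemm}\label{rescale}
If $\eps(P)\le1$ and $\|h\|_\infty\le\delta\le1$, then passing from $P$ to $P[h]$ increases each of $\eps,m,q,\lambda$ by at most $C\delta$.
\end{lemm}

\begin{proof}
Write $P=UU^*$ with $U^*U=I_d$, and let $D=\diag(e^{h_j})$. Then
\begin{equation}\label{Ph}
P[h]=DU(U^*D^2U)^{-1}U^*D=D(P+UAU^*)D,\qquad\|A\|\le C\delta .
\end{equation}
The entries of $UAU^*$ are at most $C\delta\gamma$, and its rows have Euclidean norm at most $C\delta\sqrt\gamma$. The rows therefore have $\ell_4$ norm at most $C\delta\gamma^{3/4}$. The factors $D$ multiply each entry by $1+O(\delta)$. This settles $\eps$, $m$ and $q$. For $\lambda$, use $P[h]\preceq(1+C\delta)DPD$.
\end{proof}

The next lemma is a form of frame scaling under a spectral gap, a principle due to Kwok, Lau and Ramachandran \cite{KLR}.

\begin{lemm}\label{balance}
If $\lambda(P)\le1-\kappa/2$ and $\eps(P)\le L^{-2}$, then $P[h]$ is balanced for some $h$ with $\|h\|_\infty\le CL\,\eps(P)$.
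\end{lemm}

\begin{proof}
We work on the cube $\|h\|_\infty<L^{-1/2}$. Let $\rho_j(h)=P[h]_{jj}$ and $M_{ij}=|P[h]_{ij}|^2/\rho_i(h)$. The matrix $M$ is stochastic and reversible for the probability $\pi=\rho(h)/d$, and its spectrum is nonnegative. By Lemma \ref{rescale}, $\min_j\pi_j\ge1/(2N)$ and the second eigenvalue of $M$ is at most $1-\kappa/4$. So if $f$ has $\pi$-mean zero,
\[
\|M^if\|_\infty\le\min\big\{1,\sqrt{2N}(1-\kappa/4)^i\big\}\|f\|_\infty,
\qquad\Big\|\sum_{i\ge0}M^if\Big\|_\infty\le CL\|f\|_\infty .
\]
Differentiating \eqref{Ph} along a path $h(t)$ gives $\dot\rho=2\diag(\rho)(I-M)\dot h$. The vector $f_j=(\gamma-P_{jj})/\rho_j(h)$ has $\pi$-mean zero. Consider the equation
\[
\dot h=\tfrac12\sum_{i\ge0}M^if=\tfrac12(I-M+\one\pi^*)^{-1}f,\qquad h(0)=0 .
\]
Its right side is smooth on the cube and bounded by $CL\eps(P)\le C/L$, so the solution exists on $[0,1]$. Along it $\dot\rho_j=\gamma-P_{jj}$, whence $\rho(h(1))=\gamma\one$.
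\end{proof}

\section{Main results}

\subsection{Invertibility theorems}

Fix $\F$ and $\kappa\in(0,1)$. We consider a sequence of deterministic matrices $X\in\F^{n\times p}$, with $n\to\infty$, such that
\begin{gather}
n\le(1-\kappa)p,\qquad\log p=n^{o(1)},\label{H1}\\
\Big\|\frac npXX^*-I\Big\|\le\frac1{\log^{10}p},\qquad\|X^*X-I\|_{\max}\le\frac1{\log^{10}p},\label{H2}\\
\frac np\,\psi(X^*X)\le1-\kappa.\label{H3}
\end{gather}
For a unit-norm tight frame, \eqref{H2} just says that $\mu(X)\le(\log p)^{-10}$. The matrix $(\frac np|X_i^*X_j|^2)$ is then doubly stochastic, and in the real case \eqref{H3} says that it has a spectral gap.

\begin{theo}\label{main}
Assume \eqref{H1}--\eqref{H3}, and let $T\subset\{1,\dots,p\}$ be a uniformly random set of cardinality $n$. Then $X_T$ is invertible with probability tending to one. Moreover, for every fixed $k$,
\[
n\sqrt{1-n/p}\ \big(\sigma_1(X_T),\dots,\sigma_k(X_T)\big)\longrightarrow(\zeta_1,\dots,\zeta_k)\quad\text{in law}.
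\]
In particular, for $t\ge0$,
\[
\bP\Big(\sigma_1(X_T)>\frac{t}{n\sqrt{1-n/p}}\Big)\longrightarrow
\begin{cases}e^{-t-t^2/2}&\text{if }\F=\R,\\ e^{-t^2}&\text{if }\F=\C.\end{cases}
\]
\end{theo}

\begin{theo}\label{rect}
Assume \eqref{H1}--\eqref{H3}, and let $T$ be a uniformly random set of cardinality $s\le n-\log^{20}p$. Then, for $n$ large,
\[
\bP\Big(\sigma_1(X_T)<\frac{c\,(n-s)}{n\sqrt{\log p}}\Big)\le p^{-30}.
\]
\end{theo}

\subsection{Examples}

The following corollaries are proved in Section \ref{corproofs}.

\begin{coro}\label{etf}
The conclusion of Theorem \ref{main} holds for real equiangular tight frames with $n\le(1-\kappa)p$, and for unions of two or more real mutually unbiased bases. It holds with $\F=\C$ for the union of the standard basis and the Fourier basis of $\C^n$.
\end{coro}

Thus, for almost all pairs $A,B\subset\mathbb Z/n\mathbb Z$ with $|A|+|B|=n$, no nonzero function is supported on $A$ and has its Fourier transform supported on $B$. The uncertainty principle of \cite{Tao}, which holds for all such pairs when $n$ is prime, therefore holds generically for every large $n$.

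\begin{coro}\label{hadamard}
Let $F\in\F^{p\times p}$ have entries of modulus one and satisfy $FF^*=pI$. If $\F=\C$, assume that $\|F\circ F\|\le(1-\kappa)p$, as is the case for the discrete Fourier matrix. Let $S$ and $T$ be independent uniformly random sets of $n$ rows and $n$ columns, where $p^\kappa\le n\le p-p^\kappa$. Then $F_{S,T}$ is invertible with probability tending to one, and the variables $\sqrt{n(1-n/p)}\,\sigma_i(F_{S,T})$ converge jointly in law to the $\zeta_i$.
\end{coro}

\begin{coro}\label{iid}
Let $\xi$ be a random vector in $\R^n$ with $\E\xi\xi^*=I$. Assume that for some fixed $\delta>0$, all $r\ge2$ and all symmetric $M$,
\begin{equation}\label{quad}
\big(\E|\xi^*M\xi-\tr M|^r\big)^{1/r}\le C_r\,n^{1/2-\delta}\|M\|_\HS .
\end{equation}
Let the columns of $A\in\R^{n\times n}$ be independent copies of $\xi$. Then the variables $\sqrt n\,\sigma_i(A)$ converge jointly in law to the $\zeta_i$. This applies to every sequence of isotropic log-concave vectors.
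\end{coro}

\subsection{Remarks on the various hypotheses}\label{remarks}

The gap \eqref{H3} cannot be omitted. If $X$ is the direct sum of two copies of an incoherent tight frame, then $X_T$ is singular unless $T$ takes exactly $n/2$ columns from each copy. That event has probability $O(n^{-1/2})$. In the complex case, the term $\|G\circ G\|$ in $\psi$ excludes real matrices, whose limit law is different.

The coherence bound cannot be relaxed to $O(1/\log p)$. Take a simple $D$-regular graph with $n$ edges and second eigenvalue at most $D/2$, where $D$ is a power of two and $\frac18\log_2n\le D\le\frac14\log_2n$. Index the rows by the edges, and give each vertex an orthonormal Hadamard basis on its $D$ edges. This is a unit-norm tight frame with $p=2n$, $\mu(X)=1/D$ and $\frac np\psi(X^*X)\le3/4$. A given row of $X_T$ vanishes with probability $(1-o(1))4^{-D}\ge n^{-1/2}/2$. These events are negatively correlated along a matching, and there is a matching with at least $n/(2D)$ edges. By Chebyshev's inequality, $X_T$ has a zero row with probability tending to one.

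We have not optimized the exponents $10$ and $20$, and we do not obtain a rate of convergence in Theorem \ref{main}.

\section{Proof of Theorems \ref{main} and \ref{rect}}

Replacing $X$ by $(\frac npXX^*)^{-1/2}X$ multiplies the singular values of every $X_T$ by $1+o(1)$. We may therefore assume, in this section and the next, that
\begin{equation}\label{white}
XX^*=\frac pnI,\qquad\|X^*X-I\|_{\max}\le CL^{-10},\qquad\frac np\psi(X^*X)\le1-\kappa+o(1).
\end{equation}

Draw indices $k_n,k_{n-1},\dots,k_1$, in this order, uniformly without replacement. Let $V_d$ be the orthogonal complement of $X_{k_n},\dots,X_{k_{d+1}}$, and let $\Pi_d$ be the orthogonal projection on $V_d$. Let $J_d$ be the set of the $p-n+d$ indices not drawn at that stage. The matrix
\[
P_d=\frac np\,X^*\Pi_dX
\]
is the orthogonal projection on the space of vectors of $X^*\F^n$ that vanish outside $J_d$. We regard it as a projection on $\F^{J_d}$. Set
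\[
d_*=\lceil L^{20}\rceil,\qquad d^*=\lfloor nL^{-5/\kappa}\rfloor,\qquad\nu=n(1-n/p).
\]
By \eqref{H1}, $d_*=n^{o(1)}$ and $d^*=n^{1-o(1)}$. We need two results, which are proved in Section \ref{props}.

\begin{prop}[Stability]\label{stab}
With probability at least $1-p^{-50}$, the following holds for all $d_*\le d\le n$:
\[
\dim V_d=d,\qquad\eps(P_d)\le L^{-5},\qquad m(P_d)\le L^{-5},
\]
and, if $d\le d^*$, also $\lambda(P_d)\le2L^{-1/2}$.
\end{prop}

\begin{prop}[Gaussian approximation]\label{gauss}
Let $T=\{k_1,\dots,k_n\}$.
\begin{enumerate}
\item[(i)] $X_T$ is invertible with probability tending to one.
\item[(ii)] For fixed $d$, the $d$ singular values of $\sqrt\nu\,[\Pi_dX_{k_1},\dots,\Pi_dX_{k_d}]$ converge jointly in law to those of $\Gamma_d$.
\item[(iii)] For all $d\le n$,
\[
\bP\Big(\dim V_d=d,\ \ \max_{i\le d}|\Pi_dX_{k_i}|>2\min_{i\le d}|\Pi_dX_{k_i}|\Big)\le Cd^{-20}.
\]
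\end{enumerate}
\end{prop}

\subsection{Proof of Theorem \ref{main}}

If $X_T$ is invertible, let $R_1,\dots,R_n$ be the basis dual to $\sqrt\nu X_{k_1},\dots,\sqrt\nu X_{k_n}$. Otherwise let all $R_i$ be zero. Put
\[
\Sigma_d=\frac1d\sum_{i\le d}R_iR_i^* .
\]
In the invertible case $\Sigma_n=(n\nu X_TX_T^*)^{-1}$, and $R_1,\dots,R_d$ is the basis of $V_d$ dual to $(\sqrt\nu\,\Pi_dX_{k_i})_{i\le d}$. By Proposition \ref{gauss}(i) and (ii), for fixed $d$ the $d$ largest eigenvalues of $\Sigma_d$ converge in law to the numbers $(d\,\sigma_i(\Gamma_d)^2)^{-1}$. These converge in turn to $\zeta_i^{-2}$ as $d\to\infty$. By Weyl's inequality, it is thus enough to prove that for every $\eta>0$,
\begin{equation}\label{goal}
\lim_{d\to\infty}\limsup_{n\to\infty}\ \bP(\|\Sigma_d-\Sigma_n\|>\eta)=0 .
\end{equation}

We first rule out a few very long vectors $R_j$. Let $\mathcal B_K$ be the event that $|R_j|\le Kj^{1/8}$ for all $j\le n$. We claim that
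\begin{equation}\label{BK}
\lim_{K\to\infty}\limsup_{n\to\infty}\bP(\mathcal B_K^c)=0 .
\end{equation}
Let $j\ge3$ and $d=\lceil j^{1/10}\rceil<j$, and suppose that $X_T$ is invertible. Let $\Pi$ be the orthogonal projection on the span of $R_1,\dots,R_d,R_j$, and let $x_i=\sqrt\nu\,\Pi X_{k_i}$. Then $x_jR_j^*+\sum_{i\le d}x_iR_i^*=\Pi$, and $|x_i||R_i|\ge1$ for $i\le d$. Hence
\[
|x_j||R_j|\le1+\sum_{i\le d}|x_i||R_i|\le2\sum_{i\le d}|x_i||R_i| .
\]
The draws are exchangeable, so we may apply Proposition \ref{gauss}(iii) in dimension $d+1$ after exchanging $k_j$ and $k_{d+1}$. Outside an event of probability $Cj^{-2}$, we get
\begin{equation}\label{Rj}
|R_j|\le4\sum_{i\le d}|R_i| .
\end{equation}
So with probability at least $1-C/j_0$, \eqref{Rj} holds for all $j>j_0$. If $j_0$ is large, then $4\lceil j^{1/10}\rceil^{9/8}\le j^{1/8}$ for these $j$. Induction on $j$ now gives $|R_j|\le j^{1/8}\max_{i\le j_0}|R_i|$ for all $j$. For fixed $j_0$ this maximum is bounded in probability, by Proposition \ref{gauss}(ii). This proves \eqref{BK}.

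Next let $d<d'\le\min\{2d,n\}$. Condition on $T$ and on the unordered set $\{k_1,\dots,k_{d'}\}$. Then $\Sigma_d$ is the mean of $d$ matrices sampled without replacement from $d'$ matrices whose mean is $\Sigma_{d'}$. The conditional expectation of $\|\Sigma_d-\Sigma_{d'}\|_\HS^2$ is therefore at most $d^{-1}\max_{i\le d'}|R_i|^4$. The event $\{\max_{i\le d'}|R_i|\le K(2d)^{1/8}\}$ is determined by the conditioning and contains $\mathcal B_K$. Thus
\[
\E\big[\|\Sigma_d-\Sigma_{d'}\|\,1_{\mathcal B_K}\big]\le2K^2d^{-1/4}.
\]
Summing over dyadic scales gives $\E[\|\Sigma_d-\Sigma_n\|1_{\mathcal B_K}]\le CK^2d^{-1/4}$. With \eqref{BK}, this proves \eqref{goal} and the theorem. \qed

\subsection{Proof of Theorem \ref{rect}}

Deleting columns does not decrease $\sigma_1$, so we may assume that $a=n-s\le n/2$. Let $T=\{k_{a+1},\dots,k_n\}$ and $t=\lfloor ca/L\rfloor$, with $c$ small.

Suppose that the bounds of Proposition \ref{stab} hold at $d=a+t$, and put $N=|J_d|\ge\kappa p$. The vectors $\Pi_dX_j$, $j\in J_d$, have squared norm at least $a/(2n)$. Once normalized, they form a matrix with coherence at most $2L^{-5}$ and squared norm at most $2N/a$. By Theorem \ref{quasi}, the Gram matrix of $\Pi_dX_{k_{a+1}},\dots,\Pi_dX_{k_{a+t}}$ is then at least $\frac a{4n}I$, except with probability $216N^{-50}$.

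By the Schur complement formula, the inverse of this Gram matrix is a $t\times t$ principal block of $(X_T^*X_T)^{-1}$. So, with probability at least $1-p^{-40}$, $X_T$ is injective and this block has norm at most $4n/a$. By exchangeability the same holds for the block given by any $t$ of the draws. Covering $T$ by at most $2n/t$ such blocks, we obtain
\[
\|(X_T^*X_T)^{-1}\|\le\frac{8n^2}{at}\le\frac{Cn^2L}{a^2}
\]
with probability at least $1-p^{-30}$. \qed

\section{Proof of the stability and of the Gaussian approximation}\label{props}

\subsection{Proof of Proposition \ref{stab}}

To \emph{pivot} a projection $P$ on $\F^J$ at $k\in J$ means to intersect its range with $\{y:y_k=0\}$ and to delete the coordinate $k$. Thus $P_{d-1}$ is obtained by pivoting $P_d$ at a uniformly random index. If $P_{kk}>0$, the new projection, extended by zero, equals $P-Pe_ke_k^*P/P_{kk}$. By its definition, pivoting commutes with the rescaling $P\mapsto P[h]$. This lets us divide the process into blocks and restore the balance after each of them.

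\begin{lemm}\label{block}
Let $P$ be a balanced projection of rank $d\ge L^{20}$ on $\F^J$, with $|J|=N\le p$ and $\gamma=d/N$. Assume that
\[
m(P)\le L^{-11/2},\qquad q(P)^4\le Q,\qquad\max\{\gamma,\lambda(P)\}\le\Lambda\le1,
\]
where $L^{-19}\le Q\le L^{-18}$. Let $b=\lfloor d/L\rfloor$ and $\tau=b/d$, and let $P^{(t)}$ be the result of $t$ successive uniform pivots. With probability at least $1-p^{-100}$, for all $t\le b$ the projection $P^{(t)}$ has rank $d-t$, and
\begin{align}
\eps(P^{(t)})&\le CL^{-9},\label{b1}\\
m(P^{(t)})&\le(1+\gamma\tau+C\tau^2)\,m(P)+CL^{-9},\label{b2}\\
\lambda(P^{(t)})&\le\Lambda/(1-\tau).\label{b3}
\end{align}
On the same event, with an absolute constant $C_0$,
\begin{align}
q(P^{(b)})^4&\le\big(1-\tfrac34\tau+C_0\Lambda\tau\big)Q,\label{b4}\\
\lambda(P^{(b)})&\le\Lambda-\tau\Lambda(1-\Lambda)+C\tau^2.\label{b5}
\end{align}
\end{lemm}

\begin{proof}
All constants in this proof are absolute. Note that $1/(2L)\le\tau\le1/L$. Let $J^{(t)}$ be the set of indices left at time $t$, and put $d_t=d-t$, $N_t=N-t$, $\gamma_t=d_t/N_t$. Then
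\begin{equation}\label{gam}
1-\tau\le\gamma_t/\gamma\le1,\qquad\gamma_t/\gamma=1-(1-\gamma)t/d+O(\tau^2).
\end{equation}
Vectors and matrices indexed by $J^{(t)}$ are extended by zero when needed.

Put $m_0=2L^{-11/2}$. Call $t$ \emph{regular} if $\eps(P^{(t)})\le L^{-8}$, $m(P^{(t)})\le m_0$ and $q(P^{(t)})^4\le2Q$. Let $t_*$ be the minimum of $b$ and of the first time that is not regular. Before $t_*$, each pivot lowers the rank by one. All the increments below are set to zero for $t\ge t_*$. We apply Theorem \ref{freedman} at most $Cp^2$ times, and work on the intersection of the resulting events.

\smallskip
\emph{Step 1: one pivot.} Let $t<t_*$. Let $D$ be the diagonal part of $P^{(t)}$ and let $H=P^{(t)}-D$. If $k$ is the next pivot, put $u=He_k/\sqrt{D_{kk}}$. Then $P^{(t+1)}$ is the restriction of $P^{(t)}-uu^*$ to $J^{(t+1)}$. Regularity gives
\begin{equation}\label{ubounds}
|u|\le1,\qquad\|u\|_\infty^2\le C\gamma m_0^2,\qquad\|u\|_4^4\le C\gamma Q,\qquad\E_t|u_i|^4\le C\gamma^2Q/d .
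\end{equation}
Expanding $\E_tuu^*=N_t^{-1}HD^{-1}H$, we find that on $J^{(t)}$,
\begin{equation}\label{drift}
\E_tuu^*=\frac1{d_t}\Big[(1-2\gamma_t)P^{(t)}+\gamma_t^2I+\mathcal E\Big],
\end{equation}
where $\mathcal E=P^{(t)}(\gamma_tD^{-1}-I)P^{(t)}+\gamma_t(D-\gamma_tI)$. As in the proof of Lemma \ref{rescale},
\begin{equation}\label{err}
\|\mathcal E\|\le CL^{-8},\qquad\|\mathcal E\|_{\max}\le C\gamma L^{-8},\qquad\|\mathcal Ee_i\|_4\le C\gamma^{3/4}L^{-8}.
\end{equation}

\smallskip
\emph{Step 2: the entries.} Apply Theorem \ref{freedman} to the increments $u_i\bar u_j$. By \eqref{ubounds}, the deviation is at most $C\gamma(\sqrt{\tau QL}+m_0^2L)\le C\gamma L^{-9}$. Hence, for $t\le t_*$ and $i,j\in J^{(t)}$,
\[
P^{(t)}_{ij}=P_{ij}-\sum_{r<t}\frac{(1-2\gamma_r)P^{(r)}_{ij}+\gamma_r^2\,1_{i=j}}{d_r}+O(\gamma L^{-9}).
\]
For $i=j$ the summand is $\gamma_r(1-\gamma_r)/d_r+O(\gamma L^{-8}/d)=\gamma_r-\gamma_{r+1}+O(\gamma L^{-8}/d)$. The sum telescopes, and \eqref{b1} follows for $t\le t_*$.

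For $i\ne j$ the same formula first gives $|P^{(t)}_{ij}-P_{ij}|\le C\tau|P_{ij}|+C\gamma L^{-9}$. Substituting this back, we get
\[
P^{(t)}_{ij}=\big(1-(1-2\gamma)t/d+O(\tau^2)\big)P_{ij}+O(\gamma L^{-9}).
\]
With \eqref{gam}, this gives \eqref{b2} for $t\le t_*$.

\smallskip
\emph{Step 3: monotonicity.} Let the symbol $\sharp$ stand either for complex conjugation (\emph{first case}) or, if $\F=\C$, for the identity (\emph{second case}). Put $S_t=P^{(t)}\circ(P^{(t)})^\sharp$. The projections $P^{(t)}$ decrease, so $0\preceq S_t\preceq S_0$. This gives \eqref{b3} for $t\le t_*$.

Call a vector \emph{admissible} if it is orthogonal to $\one$ in the first case; in the second case all vectors are admissible. In the first case $S_0$ has nonnegative entries and $S_0\one=\gamma\one$, so
\begin{equation}\label{S0}
S_t\preceq\gamma\Lambda I+\frac\gamma N\one\one^* .
\end{equation}
In both cases $a^*S_ta\le\gamma\Lambda|a|^2$ for admissible $a$.

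\smallskip
\emph{Step 4: the fourth moments.} Fix $i$. While $i\in J^{(t)}$, let $x=He_i$, $F_t=\|x\|_4^4$ and $w_j=|x_j|^2x_j$. We use the inequality
\[
|a-a'|^4\le|a|^4-4|a|^2\operatorname{Re}(\bar aa')+8|a|^2|a'|^2+3|a'|^4 .
\]
If $i\in J^{(t+1)}$, it gives $F_{t+1}-F_t\le\xi'+\xi''$, where
\[
\xi'=-4\operatorname{Re}(w^*uu^*e_i),\qquad\xi''=8|u_i|^2\sum_j|x_j|^2|u_j|^2+3|u_i|^4\|u\|_4^4 .
\]
Both variables vanish if the pivot is $i$, and we set them to zero afterwards. By \eqref{drift}, \eqref{err} and H\"older's inequality,
\[
\E_t\xi'\le-\frac{4(1-2\gamma_t)}{d_t}F_t+\frac Cd\gamma^3Q^{3/4}L^{-8}.
\]
The vector $y=(|x_j|^2)_j$ satisfies $|y|^2=F_t$ and $\sum_jy_j\le2\gamma$. With $S_t$ as in the first case, \eqref{ubounds} and \eqref{S0} give
\[
\E_t\xi''\le\frac{C\,y^*S_ty}{N\gamma^2}+\frac{C\gamma^3Q^2}d\le\frac Cd\Big(\Lambda F_t+\frac{\gamma^3}d+\gamma^3Q^2\Big).
\]
Since $\gamma\le\Lambda$, $F_t\le2\gamma^3Q$ and $1/d\le Q/L$, we conclude that
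\[
\E_t(\xi'+\xi'')\le-\frac4dF_t+\frac Cd\big(\Lambda+L^{-1}\big)\gamma^3Q .
\]

We turn to the fluctuations. By H\"older's inequality, $|\xi'|\le C\gamma^3m_0Q$ and $0\le\xi''\le C\gamma^3m_0^2Q$. Moreover
\[
\E_t\xi'^2\le C\gamma m_0^2\,\|\E_tuu^*\|\,|w|^2\le C\gamma^6m_0^4Q/d,\qquad\E_t\xi''^2\le C\gamma^6m_0^2Q^2/d .
\]
The deviation in Theorem \ref{freedman} is thus at most $C\gamma^3(m_0^2\sqrt Q+m_0QL)\le CL^{-3/2}\gamma^3Q$. So for $t'\le t\le t_*$ and $i\in J^{(t)}$,
\begin{equation}\label{F}
F_t\le F_{t'}-\frac4d\sum_{t'\le r<t}F_r+C\big(\Lambda\tau+L^{-3/2}\big)\gamma^3Q .
\end{equation}
In particular $q(P^{(t_*)})^4\le(1+C\tau)Q$. Together with Step 2, this shows that $t_*$ is regular. Hence $t_*=b$, and \eqref{b1}--\eqref{b3} are proved.

Taking $t=b$ in \eqref{F} gives $F_r\ge F_b-C\tau\gamma^3Q$ for all $r\le b$. Inserting this in \eqref{F} with $t'=0$, we get
\[
(1+4\tau)F_b\le(1+C\Lambda\tau+CL^{-3/2})\gamma^3Q .
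\]
Dividing by $\gamma_b^3\ge(1-\tau)^3\gamma^3$ proves \eqref{b4}.

\smallskip
\emph{Step 5: the evolution of $S_t$.} On $J^{(t+1)}$ we have $S_{t+1}=S_t-A_1-A_2+A_3$, where
\[
A_1=uu^*\circ(P^{(t)})^\sharp,\qquad A_2=P^{(t)}\circ(uu^*)^\sharp,\qquad A_3=(u\circ u^\sharp)(u\circ u^\sharp)^* .
\]
These matrices are positive semidefinite, with norm at most $\|u\|_\infty^2\le C\gamma m_0^2$. Put $W_t=S_t/\gamma_t$, so that $\|W_t\|\le2$. By \eqref{drift} and Schur's inequality, on $J^{(t)}$ both $\E_tA_1$ and $\E_tA_2$ are of the form
\[
\frac1{N_t}\big[(1-2\gamma_t)W_t+\gamma_t^2I+O(L^{-8})\big],
\]
with the error in operator norm. Also
\[
\E_tA_3=\frac1{N_t}(S_t-D^2)D^{-2}(S_t-D^2)=\frac1{N_t}\big[(W_t-\gamma_tI)^2+O(L^{-8})\big].
\]
In particular $\|\E_tA_l^2\|\le C\gamma^2m_0^2/d$ for $l=1,2,3$, and the deviations in Theorem \ref{freedman} are at most $C\gamma L^{-5}$.

Let $a$ be an admissible unit vector supported on $J^{(b)}$, and let $f_t=a^*S_ta/\gamma$. The deviations are bounded in operator norm, so $a$ may depend on all the pivots. We obtain
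\begin{equation}\label{ft}
f_t=f_0+\sum_{r<t}\frac1{\gamma N_r}\Big[|W_ra|^2-2(1-\gamma_r)a^*W_ra-\gamma_r^2\Big]+O(L^{-5}).
\end{equation}
In particular $f_t=f_0+O(\tau)$.

To bound $|W_ra|$, let $v$ be the orthogonal projection of $S_ra$ on the admissible vectors supported on $J^{(r)}$. The Cauchy--Schwarz inequality for $S_r$ gives $|v|^2=v^*S_ra\le|v|\,\gamma\sqrt{\Lambda f_r}$. In the second case $v=S_ra$. In the first case $\one^*S_ra=\sum_j(P^{(r)}_{jj}-\gamma_r)a_j$, so that $|S_ra-v|\le\gamma L^{-8}$. In both cases $|W_ra|^2\le\Lambda f_0+O(\tau)$, and \eqref{ft} yields
\begin{equation}\label{fb}
f_b\le\big(1+\tau(\Lambda-2+2\gamma)\big)f_0-\tau\gamma^2+C\tau^2 .
\end{equation}

\smallskip
\emph{Step 6: the deleted coordinates.} We improve the bound $f_0\le\Lambda$ by using the support of $a$. Let $B=W_0-\gamma I-\frac{1-\gamma}N\one\one^*$ in the first case and $B=W_0-\gamma I$ in the second. Then $f_0=\gamma+a^*Ba$, and the positive part $B_+$ of $B$ has norm at most $\Lambda-\gamma$. The vectors $g_j=B_+^{1/2}e_j$ are short:
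\[
|g_j|^2\le|B_+e_j|\le|Be_j|\le\sqrt{\gamma Q}+N^{-1/2}\le2L^{-9}.
\]
Let $Y_t=\sum_{j\in J^{(t)}}g_jg_j^*$, so that $Y_0=B_+$. The decrement $Y_t-Y_{t+1}$ is positive semidefinite, has norm at most $2L^{-9}$, and has conditional mean $Y_t/N_t$. Theorem \ref{freedman} gives
\[
Y_t=B_+-\sum_{r<t}Y_r/N_r+O(L^{-4}).
\]
As $b/N=\gamma\tau$, it follows that $Y_b=(1-\gamma\tau)B_++O(\tau^2)$. The restriction of $B_+$ to $J^{(b)}$ has the same norm as $Y_b$. Therefore
\[
f_0\le\Lambda-\gamma\tau(\Lambda-\gamma)+C\tau^2 .
\]
With \eqref{fb}, this gives $f_b\le\Lambda+\tau\Lambda(\Lambda-2+\gamma)+C\tau^2$. Multiply by $\gamma/\gamma_b=1+(1-\gamma)\tau+O(\tau^2)$ and take the maximum over $a$. The Courant--Fischer formula then gives \eqref{b5}.
\end{proof}

We now iterate the lemma. By \eqref{white}, the projection $P_n$ has $\eps,m\le CL^{-10}$, $q\le CL^{-5}$ and $\lambda\le1-\kappa+o(1)$. Balance it by Lemma \ref{balance}, with $\|h\|_\infty\le CL^{-9}$. Then repeat the following operation while the rank is at least $d_*$: perform one block of pivots, using the next indices of the sequence $k_n,k_{n-1},\dots$, and balance the result.

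Each block multiplies the rank by at most $1-1/(2L)$, so there are at most $2L^2$ blocks. By \eqref{b1}, each balancing has $\|h\|_\infty\le CL^{-8}$. It depends only on the earlier draws, so the later pivots remain uniform.

For $l\ge0$ let
\[
\Lambda_l=\max\Big\{\Big(1-\frac\kappa2\Big)\Big(1-\frac\kappa{8L}\Big)^l,\ L^{-1/2}\Big\}.
\]
Let $Q_0=L^{-19}$. Put $Q_{l+1}=(1+C_0/L)Q_l$ if $C_0\Lambda_l>1/2$, and $Q_{l+1}=Q_l$ otherwise. The first alternative occurs at most $CL$ times, so $Q_l\le CL^{-19}\le L^{-18}$.

We claim that the hypotheses of Lemma \ref{block} hold at the start of block $l$, with $\Lambda_l$ and $Q_l$, provided its conclusions held in all earlier blocks. For $l=0$ this follows from Lemma \ref{rescale}. The induction step has three parts.

\begin{itemize}
\item The ratio of rank to dimension becomes $\gamma(1-\tau)/(1-\gamma\tau)\le\gamma-\tau\gamma(1-\gamma)$. By \eqref{b5} and Lemma \ref{rescale}, this ratio and the new value of $\lambda$, before or after balancing, are at most
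\[
\Lambda_l-\tau\Lambda_l(1-\Lambda_l)+CL^{-2}\le\Big(1-\frac\kappa{8L}\Big)\Lambda_l\le\Lambda_{l+1}.
\]
In particular Lemma \ref{balance} does apply.
\item Balancing adds at most $CL^{-8}=o(\tau Q_l^{1/4})$ to $q$. By \eqref{b4}, the new value of $q^4$ is at most $(1-\tau/2+C_0\Lambda_l\tau)Q_l\le Q_{l+1}$.
\item Summing over all blocks, we have $\sum\gamma\tau\le n/(p-n)\le1/\kappa$ and $\sum\tau^2\le2$. So the product of the factors in \eqref{b2} is bounded, and $m\le CL^2\cdot L^{-8}\le L^{-11/2}$.
\end{itemize}

Thus all blocks succeed with probability at least $1-2L^2p^{-100}$. On this event each $P_d$ with $d\ge d_*$ is a rescaling of a projection met in some block, by a vector $h$ with $\|h\|_\infty\le CL^{-6}$. The bounds on $\eps(P_d)$ and $m(P_d)$ follow from Lemma \ref{rescale}.

Finally, $\Lambda_l=L^{-1/2}$ for $l\ge l_0=\lceil4\kappa^{-1}L\log L\rceil$, and block $l_0$ starts at a rank at least $n(1-1/L)^{l_0}\ge d^*$. So \eqref{b3} and Lemma \ref{rescale} give $\lambda(P_d)\le2L^{-1/2}$ for $d_*\le d\le d^*$. \qed

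\subsection{Proof of Proposition \ref{gauss}}

For $d\ge d_*$, let $\Omega_d$ be the event that the bounds of Proposition \ref{stab} hold in all dimensions from $n$ down to $d$. It is determined by $k_n,\dots,k_{d+1}$.

Fix $r\ge1$. A tensor in $(\F^n)^{\otimes2r}$ is called \emph{traceless} if its contractions vanish. If $\F=\R$, we contract over any two slots. If $\F=\C$, we contract only one of the first $r$ slots with one of the last $r$. Let $\mathcal H_d$ be the space of traceless tensors in $V_d^{\otimes r}\otimes\bar V_d^{\otimes r}$, so that $\mathcal H_{d-1}\subset\mathcal H_d$. Put
\[
\Theta=\frac1p\sum_{j=1}^pX_j^{\otimes r}\otimes\bar X_j^{\otimes r},
\]
and let $\Theta_d$ be the orthogonal projection of $\Theta$ on $\mathcal H_d$.

\begin{lemm}\label{tensor}
For fixed $r$, we have $\E\big[|\Theta_{d_*}|^2\,1_{\Omega_{d_*}}\big]\le n^{-2r-1+o(1)}$.
\end{lemm}

\begin{proof}
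Let $d_*<d\le d^*$, and condition on draws $k_n,\dots,k_{d+1}$ for which $\Omega_d$ holds. Write $N=|J_d|$, $\gamma=d/N$ and $x_j=\sqrt{n/p}\,\Pi_dX_j$. These vectors have Gram matrix $P_d$, and $\sum_jx_jx_j^*=\Pi_d$. The next space is $V_{d-1}=V_d\cap z^\perp$, where $z=x_{k_d}/|x_{k_d}|$. Since $\eps(P_d)\le L^{-5}$,
\begin{equation}\label{z1}
\E zz^*\succeq\frac{1-L^{-5}}d\,\Pi_d .
\end{equation}

We next show that for every operator $M$ on $V_d$ with $\tr M=0$,
\begin{equation}\label{z2}
\E|z^*Mz|^2\le\frac{CL^{-1/2}}d\|M\|_\HS^2 .
\end{equation}
Let $W=P_d\circ\bar P_d/\gamma$, and let $a\perp\one$ be a unit vector. The compression of $W$ to the span of $a$ and $\one/\sqrt N$ has diagonal entries $a^*Wa$ and $1$. Its off-diagonal entries have modulus at most $L^{-5}$. Its smaller eigenvalue is at most $\lambda_2(W)\le2L^{-1/2}$. Hence $a^*Wa\le3L^{-1/2}$.

Now take $a_j=x_j^*Mx_j$. Then $\sum_ja_j=\tr M=0$, so
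\[
|a|^2\le\|M\|_\HS\Big\|\sum_ja_jx_jx_j^*\Big\|_\HS=\|M\|_\HS\,(\gamma\,a^*Wa)^{1/2}\le\|M\|_\HS\,(3\gamma L^{-1/2})^{1/2}|a| .
\]
As $\E|z^*Mz|^2\le2|a|^2/(N\gamma^2)$, this proves \eqref{z2}.

If $\F=\C$, the vectors $x_j\otimes x_j$ have Gram matrix $P_d\circ P_d$, whose norm is at most $2\gamma L^{-1/2}$. In that case we also have
\begin{equation}\label{z3}
\big\|\E(z\otimes z)(z\otimes z)^*\big\|\le CL^{-1/2}/d .
\end{equation}

Let $Z_i$ act on the $i$-th slot as the projection on $z$ for $i\le r$, and on $\bar z$ for $i>r$. These projections commute, so the Bonferroni inequality gives
\[
\prod_{i=1}^{2r}(I-Z_i)\preceq I-\sum_iZ_i+\sum_{i<j}Z_iZ_j .
\]
The left side is a projection whose range contains $\mathcal H_{d-1}$. Therefore
\[
|\Theta_{d-1}|^2\le|\Theta_d|^2-\sum_i|Z_i\Theta_d|^2+\sum_{i<j}|Z_iZ_j\Theta_d|^2 .
\]
By \eqref{z1}, $\E|Z_i\Theta_d|^2\ge(1-L^{-5})|\Theta_d|^2/d$. To bound $\E|Z_iZ_j\Theta_d|^2$, fix the indices in the other $2r-2$ slots. If $(i,j)$ is a pair over which we contract, the resulting slice is a traceless operator on $V_d$, and \eqref{z2} applies. Otherwise $\F=\C$, and \eqref{z3} or its conjugate applies. Summing over the slices, we obtain
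\[
\E|\Theta_{d-1}|^2\le\Big(1-\frac{2r-C_rL^{-1/2}}d\Big)|\Theta_d|^2 .
\]

Since $\Omega_{d-1}\subset\Omega_d$, we may iterate this from $d^*$ down to $d_*+1$. The product of the factors is at most $n^{-2r+o(1)}$. Finally,
\[
|\Theta_{d^*}|^2\le|\Theta|^2=\frac1{p^2}\sum_{i,j}|X_i^*X_j|^{2r}\le\frac{C_r}{p^2}\|X^*X\|_\HS^2=\frac{C_r}n.\qedhere
\]
\end{proof}

Write $V=V_{d_*}$ and $N=|J_{d_*}|$. Given $k_n,\dots,k_{d_*+1}$, let $y$ be chosen uniformly among the $N$ vectors $\sqrt{nN/p}\ \Pi_{d_*}X_j$, $j\in J_{d_*}$. We write $\E_y$ and $\bP_y$ for this choice. On $\Omega_{d_*}$, every value of $y$ satisfies
\begin{equation}\label{shell}
|y|^2=(1+O(L^{-5}))\,d_* .
\end{equation}

\begin{lemm}\label{moments}
Fix $r_0$. There is an event $\Omega'\subset\Omega_{d_*}$, determined by $k_n,\dots,k_{d_*+1}$ and of probability at least $1-n^{-1/3}$, on which the following holds for all $r\le r_0$.
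\begin{enumerate}
\item[(a)] Uniformly over unit vectors $v\in V$, $\E_y|v^*y|^{2r}=\E|g|^{2r}+o(1)$, where $g$ is standard Gaussian in $\F$.
\item[(b)] If $r$ is even, then $\E_y(y^*My)^r\le C_r$ for every Hermitian $M$ on $V$ with $\tr M=0$ and $\|M\|_\HS\le1$.
\end{enumerate}
\end{lemm}

\begin{proof}
The projection of $\E_y\,y^{\otimes r}\otimes\bar y^{\otimes r}$ on $\mathcal H_{d_*}$ is $n^r(N/p)^{r-1}\Theta_{d_*}$, because the columns already drawn are orthogonal to $V$. Let $\Omega'$ be the part of $\Omega_{d_*}$ where this tensor has norm at most $n^{-1/4}$ for all $r\le r_0$. Proposition \ref{stab}, Lemma \ref{tensor} and Markov's inequality give the stated probability.

Let $M$ be Hermitian on $V$ with $\|M\|_\HS\le1$, and let $f(y)=(y^*My)^r$. The polynomial $\mathsf Hf$ of \eqref{harm} is harmonic on $V$ and invariant under multiplication of $y$ by unit scalars. It is therefore the pairing of $y^{\otimes r}\otimes\bar y^{\otimes r}$ with an element of $\mathcal H_{d_*}$, namely its symmetrized coefficient tensor. That tensor has norm at most $d_*^{C_r}=n^{o(1)}$. So on $\Omega'$ we have $\E_y\mathsf Hf=o(1)$, uniformly in $M$. By \eqref{shell}, this reads
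\begin{equation}\label{rec}
\sum_{i=0}^r\frac{(-1)^i}{(2\beta)^i\,i!}\,\E_y\big[(1+o(1))\Delta^if(y)\big]=o(1),
\end{equation}
where the factors $1+o(1)$ are uniform in $y$.

For (a), take $M=vv^*$. We have $\Delta|v^*y|^{2r}=2r(2r+\beta-2)|v^*y|^{2r-2}$, so \eqref{rec} expresses $\E_y|v^*y|^{2r}$ through the lower moments. A standard Gaussian vector $y'$ satisfies the same relation exactly, since $\E[e^{-\Delta/(2\beta)}f(y')]=f(0)=0$. Induction on $r$ gives (a).

For (b), we use the following identities, valid for powers $A,B$ of $M$:
\[
\Delta(y^*Ay)=2\beta\tr A,\qquad\nabla(y^*Ay)\cdot\nabla(y^*By)=4y^*ABy .
\]
They show that $\Delta^if$ is a sum of boundedly many terms with bounded coefficients. Each term is a product of factors $\tr M^j$ and of exactly $r-i$ factors $y^*M^jy$, with $j\ge1$. All the traces have modulus at most $1$. For $j\ge2$ we have $|y^*M^jy|\le|My|^2$. Diagonalizing $M$, and using (a) with Minkowski's inequality, shows that $|My|^2$ has $L^r$ norm at most $C_r$. Let $\alpha$ be the $L^r$ norm of $y^*My$. Then \eqref{rec} and H\"older's inequality give $\alpha^r\le C_r(1+\alpha)^{r-1}$, so $\alpha$ is bounded.
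\end{proof}

We draw two consequences. Both hold simultaneously for all subspaces $U\subset V$ of dimension $d$, so they apply to subspaces that depend on the later draws. Let $\Pi_U$ be the orthogonal projection on $U$.

First, apply (b) with $r=r_0=42$ and $M=d^{-1/2}(\Pi_U-\frac d{d_*}\Pi_{d_*})$. By \eqref{shell} and Markov's inequality, on $\Omega'$,
\begin{equation}\label{tail}
\bP_y\big(|\Pi_Uy|^2\notin[d/2,2d]\big)\le Cd^{-21}.
\end{equation}

Second, let $\omega$ be an independent uniform unit scalar of $\F$. For unit $v\in U$, the variable $v^*(\omega y)$ is invariant under unit scalars, and by (a) its moments converge to those of $g$. Here $r_0$ is arbitrary. The method of moments and the Cram\'er--Wold theorem give the following statement.
\begin{itemize}
\item[(G)] For fixed $d$, the bounded Lipschitz distance between the law of $\omega\Pi_Uy$ and the standard Gaussian law on $U$ tends to zero in probability, uniformly in $U$.
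\end{itemize}

Now let $d\le d_*$. Given $k_n,\dots,k_{d+1}$, each of $k_1,\dots,k_d$ is uniform on $J_d$. This set consists of all but at most $d_*=o(N)$ elements of $J_{d_*}$. If $\dim V_d=d$, we can therefore apply \eqref{tail} and (G) with $U=V_d$ to these draws. We lose at most a factor $2$ in \eqref{tail}, and $o(1)$ in (G).

We prove (i). If $X_T$ is singular and $\Omega'$ holds, then for some $d\le d_*$ we have $\dim V_d=d$ and $\Pi_dX_{k_d}=0$. The intersection of this event with $\Omega'$ has probability at most $Cd^{-21}$ by \eqref{tail}. For each fixed $d$ its probability tends to zero by (G). Summing over $d$, dominated convergence gives (i).

We prove (ii). For fixed $d$, the conditional law of $(k_1,\dots,k_d)$ is within $o(1)$ in total variation of the law of $d$ independent uniform elements of $J_{d_*}$. Multiplying columns by unit scalars does not change singular values, and $nN/p=(1+o(1))\nu$. So (ii) follows from (i) and (G).

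We prove (iii). For $d\ge d_*$, the probability in question is at most $p^{-50}$ by Proposition \ref{stab}. For $d<d_*$, \eqref{tail} and a union bound show that it is at most $n^{-1/3}+Cd^{-20}$. Since $n^{-1/3}\le d_*^{-20}$, this completes the proof. \qed

\section{Proof of the corollaries}\label{corproofs}

Write $G=X^*X$. Theorem \ref{main} holds for every deterministic sequence satisfying its hypotheses. It therefore also applies to random matrices $X$, independent of $T$, that satisfy them with probability tending to one.

\subsection{Proof of Corollary \ref{etf}}

All these matrices are unit-norm tight frames with $p\le n(n+1)$ and $\mu(X)\le n^{-1/2}$, so only \eqref{H3} needs checking.

For an equiangular frame, $G\circ G=(1-\mu(X)^2)I+\mu(X)^2\one\one^*$, and so $\psi(G)\le1$. For a union of mutually unbiased bases, $G\circ\bar G$ has the simple eigenvalue $p/n$, and its other eigenvalues are $0$ and $1$. Finally, the $n\times n$ Fourier matrix $F=(e^{2\pi ijk/n})$ satisfies $\|F\circ F\|\le\sqrt{2n}$. For the union of the standard and Fourier bases this gives $\|G\circ G\|\le1+\sqrt{2/n}$. \qed

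\subsection{Proof of Corollary \ref{hadamard}}

Complementary square submatrices of a unitary matrix have the same singular values, apart from those equal to one. So we may assume that $n\le p/2$. Let $X$ consist of the rows of $F$ in $S$, divided by $\sqrt n$. This is a unit-norm tight frame. Hoeffding's inequality for sampling without replacement gives $\mu(X)\le C\sqrt{L/n}$ with probability tending to one.

Let $f_a^*$ be the $a$-th row of $F$, let $\sharp$ be as in the proof of Lemma \ref{block}, and put $w_{ab}=f_a\circ f_b^\sharp$. Then
\[
W:=\frac np\,G\circ G^\sharp=\frac1{np}\sum_{a,b\in S}w_{ab}w_{ab}^* .
\]
If one of the two indices is fixed and the other runs over all rows, the matrices $w_{ab}w_{ab}^*$ sum to $pI$. Replacing one element of $S$ therefore changes $W$ by at most $2/n$ in norm. Theorem \ref{freedman}, applied to the Doob martingale that reveals $S$ one element at a time, gives $\|W-\E W\|\le C\sqrt{L/n}$ with probability tending to one. A direct computation gives
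\[
\E W=\alpha I+\frac{1-\alpha}{p^2}\sum_{a=1}^pw_{aa}w_{aa}^*,\qquad\alpha=\frac{n-1}{p-1}\le\frac12 .
\]
When $\sharp$ is conjugation, the last sum has rank one, so $\lambda_2(\E W)=\alpha$. When $\sharp$ is the identity, the sum has norm $\|F\circ F\|^2$, so $\|\E W\|\le1-\kappa/2$. Thus Theorem \ref{main} applies with $\kappa/4$ in place of $\kappa$. \qed

\subsection{Proof of Corollary \ref{iid}}

We may assume that $\delta\le1/2$. Let $p=n^2$ and $X_j=\xi_j/\sqrt n$, where $\xi_1,\dots,\xi_p$ are independent copies of $\xi$. Then $\sqrt nX_T$ has the law of $A$.

Apply \eqref{quad} with $r$ large, to $M=I$ and to rank-one projections. Markov's inequality and a union bound give $\|G-I\|_{\max}\le2n^{-\delta/2}$ with probability tending to one. In particular we may replace $\xi$ by $\xi1_{|\xi|^2\le2n}$. This changes $\E\xi\xi^*$ by $O(1/n)$.

The nonzero eigenvalues of $\frac npG\circ G$ are those of
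\[
\Phi=\frac1{np}\sum_j(\xi_j\otimes\xi_j)(\xi_j\otimes\xi_j)^* .
\]
By \eqref{quad} with $r=2$, the matrix $\E\Phi$ is at most a rank-one projection plus $Cn^{-2\delta}I$. Both $\Phi$ and $\frac npXX^*$ are sums of independent positive semidefinite matrices of norm at most $4/n$, and their means have bounded norm. By Theorem \ref{freedman}, they lie within $C\sqrt{L/n}$ of their means with probability tending to one. This verifies \eqref{H2} and \eqref{H3}.

If $\xi$ is isotropic and log-concave, its Poincar\'e constant is $O(\log n)$ by \cite{Kl}. Hence $\operatorname{Var}(\xi^*M\xi)\le C\log n\,\|M\|_\HS^2$. Under a log-concave law, the $L^r$ norm of a quadratic polynomial is at most $C_r$ times its $L^2$ norm \cite{CW}. This gives \eqref{quad}. \qed

\end{document}
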